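# Infinite-order naturality in involutive Heegaard Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Heegaard Floer complex in torsion $\mathrm{Spin}^c$ structures, its conjugation symmetry, and the involutive complex are natural to infinite order. That is, they form homotopy coherent local systems over the classifying space of the diffeomorphism group of a three-manifold with a framed basepoint. The proof rests on a model for this classifying space as a poset of Heegaard splittings, and on a doubling construction for families.

## 1. Introduction

Let $Y$ be a closed, connected, oriented 3-manifold with a basepoint $w$. To a Heegaard diagram $\mathcal H$ for $(Y,w)$, Ozsváth and Szabó [OS04] assign a chain complex $CF^-(\mathcal H)$ over $R=\mathbb F[U]$, where $\mathbb F=\mathbb Z/2$. A sequence of Heegaard moves induces a homotopy equivalence $\Psi_{\mathcal H\to\mathcal H'}$. Juhász, Thurston and Zemke [JTZ21] showed that its homotopy class does not depend on the sequence. This is *first-order* naturality. Second-order naturality asks for the homotopies to be canonical up to further homotopy, and so on.

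Hendricks and Manolescu [HM17] combined $\Psi_{\mathcal H\to\overline{\mathcal H}}$ with the tautological isomorphism $\eta\colon CF^-(\overline{\mathcal H})\to CF^-(\mathcal H)$ to obtain a map $\iota$. For a self-conjugate $\mathrm{Spin}^c$ structure $\mathfrak s$, they defined
$$CFI^-(Y,\mathfrak s)=\big(CF^-(Y,\mathfrak s)[Q]/Q^2,\ \partial+Q(\mathrm{id}+\iota)\big).$$
They also raised the problem of naturality to infinite order, which is suggested by Seiberg–Witten theory.

Hendricks, Hom, Stoffregen and Zemke [HHSZ22, Theorem 1.1] proved first-order naturality of $CFI^-$ for manifolds equipped with a framing $\xi$ of $T_wY$. This is one instance of second-order naturality for $CF^-$. Other work carries first-order naturality to integer coefficients [Gar23, AM25] and to real Heegaard Floer homology [GM26]; see also [Qin25]. To our knowledge, even second-order naturality has not been proved in general, for either $CF^-$ or $CFI^-$.

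In this paper we prove naturality of both to all orders. Write $G=\mathrm{Diff}^f(Y,w)$ for the topological group of diffeomorphisms fixing $w$ and $\xi$. Throughout, $CF^-(Y)$ is the sum over the torsion $\mathrm{Spin}^c$ structures, which include the self-conjugate ones. A *local system* is meant in the homotopy coherent sense of Section 2.1.

**Theorem 1.1.** *Counting holomorphic polygons defines a local system $\mathcal{CF}(Y)$ of graded $\mathbb F[U]$-complexes over $BG$, and a self-equivalence $\iota$ of $\mathcal{CF}(Y)$, with the following properties.*

1. *The fiber is $CF^-(Y)$, and $\iota$ restricts on it to the Hendricks–Manolescu involution, up to homotopy.*
2. *The monodromy is the action of $\pi_0(G)$ constructed in [JTZ21].*
3. *The auxiliary choices are unique up to coherent homotopy. For every $n$, choices made over $BG\times\partial\Delta^n$ extend over $BG\times\Delta^n$.*

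**Theorem 1.2.** *Let $\mathfrak s$ be self-conjugate, with stabilizer $G_{\mathfrak s}\subseteq G$. The cone of $Q(\mathrm{id}+\iota)$ defines a local system of $\mathbb F[U,Q]/Q^2$-complexes over $BG_{\mathfrak s}$ with fiber $CFI^-(Y,\mathfrak s)$. It is independent of choices in the same sense.*

To compare this with [HHSZ22], pull the local system back to the contractible space of embedded Heegaard splittings constructed in Section 3. Paths give transition maps. Disks show that these are unique up to $\mathbb F[U,Q]/Q^2$-equivariant homotopy and compose correctly, which is first-order naturality. Three-balls show that the homotopies are canonical, and higher balls give the remaining orders.

It follows that every smooth $Y$-bundle with a framed section has Floer complexes forming a local system over its base, naturally under pullback. In particular there are homomorphisms
$$\pi_k(G)\to H_k\big(\mathrm{End}_{\mathbb F[U,Q]/Q^2}\,CFI^-(Y,\mathfrak s)\big),\qquad k\geq 1.$$
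The hat, plus and infinity versions follow by changing coefficients.

*Remark.* By Theorem 1.1(2), our involutive transition maps agree up to homotopy with those of [HHSZ22] after setting $Q=0$. We do not compare the $Q$-terms. We also do not treat links or families of cobordisms, and we do not construct the coherent trivialization of $\iota^2$ which a $\mathrm{Pin}(2)$-theory would involve.

### 1.1. A poset of Heegaard splittings

The proof in [JTZ21] classifies bifurcations in two-parameter families of gradients. We avoid any such classification. We define a poset $\mathcal P$ of Heegaard splittings of $Y$, in which one moves upward by drilling arcs out of the beta handlebody, and we prove the following.

**Theorem 1.3.** *There is a weak equivalence $|\mathcal P|\simeq BG$.*

Drilling arcs acts on Floer complexes by a 1-handle map followed by multiplication with a top-degree class of $\#^k S^1\times S^2$. There is no homology above that class, so the higher homotopies are unobstructed.

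This use of top-degree classes comes from the hypercube filling argument of Manolescu and Ozsváth [MO10]. The doubling description of $\iota$ comes from [Zem21] and [HHSZ22], and our Proposition 4.3 extends [HHSZ22, Proposition 6.5]. Floer theory for families and coherent diagrams of Floer complexes appear in [Hut08, HLS16]. Section 3 uses semisimplicial methods and parallel copies in the manner of [GRW14]. Spaces of splittings of fixed genus are studied in [JM13], and a different model for $B\mathrm{Diff}$, using sphere systems, appears in [BBS24].

### 1.2. Organization

Section 2 contains the algebra. Section 3 proves Theorem 1.3. Section 4 compares polygon counts on nested surfaces. Section 5 builds a coherent diagram from a family of splittings, and Section 6 constructs the family which encodes the involution. Section 7 proves Theorems 1.1 and 1.2.

## 2. Algebraic preliminaries

### 2.1. Coherent diagrams

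A *coherent diagram* over a poset consists of finitely generated, free, graded complexes $C_p$, together with maps $f_{p_0\cdots p_l}\colon C_{p_0}\to C_{p_l}$ of degree $l-1$ for $p_0<\dots<p_l$ and $l\geq1$. They satisfy
$$[\partial,f_{p_0\cdots p_l}]=\sum_{0<i<l}\big(f_{p_0\cdots\widehat{p_i}\cdots p_l}+f_{p_i\cdots p_l}\circ f_{p_0\cdots p_i}\big).\tag{2.1}$$
This is a map from the nerve of the poset to the dg nerve of the category of complexes [Lur17, Section 1.3.1].

A *local system* over a space is a map to the maximal Kan subcomplex of the dg nerve. Thus a coherent diagram in which every $f_{pq}$ is a homotopy equivalence is a local system over the realization of the poset.

An endomorphism $\iota$ of a coherent diagram has components $\iota_{p_0\cdots p_l}$ of degree $l$, for $l\geq0$. Its defining relations say that the differentials $\partial+Q(\mathrm{id}+\iota_p)$ and the maps $f_{p_0\cdots p_l}+Q\iota_{p_0\cdots p_l}$ form a coherent diagram over $R[Q]/Q^2$. This is the cone in Theorem 1.2.

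### 2.2. Compression

We will change alpha and beta curves at the same time. This requires a simplicial analog of the compression of hyperboxes.

Let $\mathcal O_l$ be the dg category over $\mathbb F$ with objects $\{0,\dots,l\}^2$ which is freely generated by symbols $[\mathbf i|\mathbf j]$. Here $\mathbf i,\mathbf j\subseteq\{0,\dots,l\}$ are nonempty and not both singletons. The symbol goes from $(\min\mathbf i,\min\mathbf j)$ to $(\max\mathbf i,\max\mathbf j)$ and has degree $|\mathbf i|+|\mathbf j|-3$. Its differential is
$$\sum_{i\text{ interior}}[\mathbf i\setminus i|\mathbf j]+\sum_{j\text{ interior}}[\mathbf i|\mathbf j\setminus j]+\sum_{(i,j)}[\mathbf i_{\geq i}|\mathbf j_{\geq j}]\circ[\mathbf i_{\leq i}|\mathbf j_{\leq j}].$$
The last sum runs over the elements of $\mathbf i\times\mathbf j$ other than the least and the greatest.

**Lemma 2.1.** *The complex $\mathcal O_l((0,0),(l,l))$ has homology $\mathbb F$, in degree zero. Any composite of degree zero symbols generates it.*

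*Proof.* Let $E$ be the incidence algebra of $\{0<\dots<l\}$, and let $\mathrm BE$ be its reduced bar construction. Then $\mathcal O_l$ is the cobar construction $\Omega(\mathrm BE\otimes\mathrm BE)$. The shuffle map $\mathrm BE\otimes\mathrm BE\to\mathrm B(E\otimes E)$ is a quasi-isomorphism of dg coalgebras. The filtration of each cobar construction by word length is finite. Hence $\mathcal O_l\simeq\Omega\mathrm B(E\otimes E)\simeq E\otimes E$. ∎

A *compression rule* on a poset assigns to each chain $p_0<\dots<p_l$ an element $c_{p_0\cdots p_l}\in\mathcal O_l((0,0),(l,l))$ of degree $l-1$. We require that $c_{p_0p_1}$ generate homology and that (2.1) hold, where the elements for subchains are included in $\mathcal O_l$ by relabeling.

A rule given on a subcomplex of the nerve extends to the whole nerve. Indeed, the right side of (2.1) is a cycle of degree $l-2$. For $l=2$ it is the sum of two generators of $H_0$, and for $l>2$ it lies in a vanishing group.

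### 2.3. Truncation

Let $V$ be a finite-dimensional complex over $\mathbb F$ with $H_{>0}(V)=0$ and $H_0(V)=\mathbb F$. Write $\tau V$ for the subcomplex spanned by the elements of positive degree and the cycles of degree zero. There is a unique nonzero degree zero chain map $\varepsilon\colon\tau V\to\mathbb F$, and it is a quasi-isomorphism.

This class of complexes is closed under tensor products. A subcomplex $V'\subseteq V$ satisfies $\tau V'=V'\cap\tau V$. Therefore
$$\bigcap_{j=1}^k V_1\otimes\dots\otimes V_{j-1}\otimes\tau(V_j\otimes\dots\otimes V_k)=\tau\big(V_1\otimes\tau(V_2\otimes\cdots\otimes\tau V_k)\big).\tag{2.2}$$
In particular, $\varepsilon$ is a quasi-isomorphism on this intersection.

## 3. A model for the classifying space

In this section, we define $\mathcal P$ and prove Theorem 1.3.

### 3.1. The poset

Fix a disk $D\subset\partial D^3$ and an arc $e\subset\partial D$. Fix also disjoint disks $D_1,D_2,\ldots\subset\partial D^3$, each meeting $D$ in an arc of $\partial D\setminus e$. Attach a 1-handle $h_i$ with both feet in the interior of $D_i$. This turns $D_i$ into a punctured torus $\mathbb T_i$, containing the belt circle $m_i$. For a finite nonempty set $S\subset\mathbb N$, put
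$$H_S=D^3\cup\bigcup_{i\in S}h_i,\qquad F_S=D\cup\bigcup_{i\in S}\mathbb T_i.$$
The complement of $F_S$ in $\partial H_S$ is a disk.

**Definition 3.1.** An element $x$ of $\mathcal P$ is a pair $(S_x,B_x)$. Here $B_x$ is a handlebody with boundary $\partial H_{S_x}$, taken up to diffeomorphism rel boundary, such that $H_{S_x}\cup B_x\cong Y$ as oriented manifolds. We write $x\leq y$ if $S_x\subseteq S_y$ and
$$B_x=B_y\cup\bigcup_{i\in S_y\setminus S_x}h_i.$$

Use the framing to identify $D^3$ with a ball in $Y$, so that $w$ is an endpoint of $e$. Let $M$ be the closure of its complement. We replace $G$ by the weakly equivalent group $\mathrm{Diff}_\partial(M)$.

### 3.2. Spaces of tangles

A *tangle* consists of a finite set $S$ of labels and disjoint, parametrized, normally framed arcs in $M$, one for each $i\in S$. The $i$th arc joins the centers of the feet of $h_i$. Near their ends, the arcs are vertical and standardly framed in a fixed collar, uniformly so in compact families.

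A tangle is *free* if its exterior is a handlebody. Thickening a nonempty free tangle gives an embedding of $H_S$ in $Y$, and hence an element of $\mathcal P$, called its *type*.

For a possibly empty tangle $T_\circ$, let $\mathcal X(T_\circ)$ be the space of nonempty tangles $T$, disjoint from $T_\circ$, such that $T_\circ\cup T$ is free. It is a topological poset under inclusion.

**Proposition 3.2.** *For every $T_\circ$, the realization $|\mathcal X(T_\circ)|$ is weakly contractible.*

*Proof.* Write $\mathcal X=\mathcal X(T_\circ)$. The exterior of $T_\circ$ has connected boundary. Split it into a handlebody and a compression body built on that boundary, with at least one 1-handle. Take the cores of the 1-handles and slide their ends to the feet of any unused handles. This gives a point of $\mathcal X$.

Assume inductively that all of the spaces in the statement are $(n-1)$-connected, and let $f\colon S^n\to|\mathcal X|$. Let $\mathcal Y\subset\mathcal X\times\mathcal X$ be the poset of disjoint pairs $(T,T^*)$.

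*Step 1: the two projections of any map $S^n\to|\mathcal Y|$ are homotopic.* Let $Z_{p,q}$ be the space of pairs of chains
$$(T_0,T^*_0)<\dots<(T_p,T_p^*)\ \text{ in }\mathcal Y,\qquad T'_0<\dots<T'_q\ \text{ in }\mathcal X,$$
with $T_p\cup T_p^*\subsetneq T_0'$. By isotopy extension, $|Z_{p,\bullet}|$ is a fiber bundle over the space of $p$-simplices of $\mathcal Y$. Its fiber is $|\mathcal X(T_\circ\cup T_p\cup T^*_p)|$, so the projection is $n$-connected.

A levelwise $n$-connected map of semisimplicial spaces has $n$-connected realization [ERW19, Section 2]. Thus any map $S^n\to|\mathcal Y|$ lifts to $|Z|$ up to homotopy. On $|Z|$, both projections are linearly homotopic to the map which records $T'_\bullet$.

*Step 2: a normal form for $f$.* A *system* is a triangulation of $S^n$ with continuous maps $T_\sigma\colon\sigma\to\mathcal X$ on the closed simplices, such that $T_\sigma(u)\subseteq T_{\sigma'}(u)$ for $u\in\sigma'\subseteq\sigma$. It is a functor on the topological poset of pairs $(\sigma,u\in\sigma)$, whose realization is equivalent to $S^n$. It therefore defines a homotopy class of maps $S^n\to|\mathcal X|$, which subdivision does not change.

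The class of $f$ comes from a system. To see this, let $t_S(u)$ be the barycentric weight in $f(u)$ of the tangle with label set $S$. Triangulate so finely that on each closed simplex some $t_S$ is everywhere positive. Let $T_\sigma$ be the tangle for the largest such $S$. The resulting map is linearly homotopic to $f$.

*Step 3: a disjoint null-homotopic system.* Choose $T^*\in\mathcal X$ whose labels do not occur in the system. Choose a thin tubular neighborhood $T^*\times D^2$, vertical near $\partial M$ and disjoint from $T_\circ$.

For each $u\in S^n$, Sard's theorem shows that almost every copy $T^*\times\{p\}$ misses all of the tangles $T_\sigma(u)$. For fixed $p$, this condition is open in $u$. Hence there are distinct copies $T_1^*,\dots,T_k^*$ and an open cover $O_1,\dots,O_k$ of $S^n$ such that $T_j^*$ misses the system over $O_j$.

The union of $T_\circ$ with any nonempty set of copies has handlebody exterior. Indeed, each copy after the first is boundary parallel in the exterior of the preceding union.

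All of these arcs are vertical in one thin collar. Inside it, drag the ends of the copies to the feet of distinct unused handles, avoiding $T_\circ$ and the system. This makes the copies into tangles and preserves the properties just established.

Subdivide until each closed simplex lies in some $O_j$, and put $T^*_\sigma=\bigcup_{\sigma\subset O_j}T_j^*$. Then $(T_\sigma,T_\sigma^*)$ is a system in $\mathcal Y$. Its first projection is $f$. Its second is null-homotopic, because $T^*_\sigma$ is contained in the fixed element $T_1^*\cup\dots\cup T_k^*$ of $\mathcal X$. Step 1 completes the induction. ∎

*Proof of Theorem 1.3.* Let $\mathcal X=\mathcal X(\emptyset)$, and fix a chain $x_0<\dots<x_l$ in $\mathcal P$. A chain of tangles of these types is determined by its largest member, which may be any tangle of type $x_l$.

Such tangles exist by the disk theorem, and they form one open $G$-orbit. The stabilizer is weakly equivalent to $\mathrm{Diff}_\partial(B_{x_l})$, which is contractible for a handlebody [Hat76, Hat83]. Thus the homotopy quotient by $G$ of the space of $l$-simplices of $\mathcal X$ is equivalent to the set of $l$-simplices of $\mathcal P$. Realizing and applying Proposition 3.2 gives
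$$|\mathcal P|\xleftarrow{\ \simeq\ }|\mathcal X|\times_GEG\xrightarrow{\ \simeq\ }BG.\qquad∎$$

## 4. Holomorphic polygons on nested surfaces

In this section, we prove the analytic result on which the construction depends.

A *surface* $F$ will be compact, connected and oriented, with positive genus and connected boundary. Floer complexes on $F$ are computed on the closed surface $\widehat F$ obtained by collapsing $\partial F$ to the basepoint $w$. A *handlebody on $F$* is a handleslide class of complete systems of attaching curves in $\operatorname{int}F$.

We say $F\subseteq F'$ are *nested* if $F'$ is obtained by gluing finitely many disjoint surfaces to $F$, each along one arc of $\partial F$. For $F\neq F'$ we then have $\widehat{F'}=\widehat F\#\Sigma^0$. If all attaching curves avoid $\partial F$, the connected sum is taken in the region of the basepoint.

### 4.1. Geodesic tuples

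Two handlebodies $H,H'$ on a surface of genus $g$ determine a 3-manifold $Y(H,H')$. We call the pair *standard* if this is $\#^kS^1\times S^2$ for some $k\geq0$. Put
$$d(H,H')=g-b_1(Y(H,H')).$$
The Betti number is the dimension of the intersection of two Lagrangians in $H_1(F;\mathbb Q)$. Hence $d$ satisfies the triangle inequality. It is also additive under connected sums.

**Definition 4.1.** A tuple $(H_0,\dots,H_n)$ is *geodesic* if $d(H_0,H_n)=\sum_i d(H_{i-1},H_i)$ and, whenever $i<j<k$, at least one of $(H_i,H_j)$ and $(H_j,H_k)$ is standard.

Subtuples and connected summands of geodesic tuples are geodesic.

Write $CF(\gamma,\gamma')$ for the summand of $CF^-$ in torsion $\mathrm{Spin}^c$ structures, and $\widehat{CF}$ for its reduction mod $U$. We grade it by $|\mathbf x|=\operatorname{gr}(\mathbf x)-b_1/2$, where the generator for $S^3$ has $\operatorname{gr}=0$. For a standard pair, both complexes have $H_{>0}=0$ and $H_0=\mathbb F$. We call the generator of $H_0$ the *top class*.

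**Lemma 4.2.** *Let $(\gamma_0,\dots,\gamma_n)$ be weakly admissible and geodesic. Let $\psi$ be a class of polygons with torsion inputs $\mathbf x_1,\dots,\mathbf x_n$ and output $\mathbf y$.*

1. *The output is torsion, and the Maslov index satisfies $\operatorname{ind}(\psi)-2n_w(\psi)=\sum_i|\mathbf x_i|-|\mathbf y|$.*
2. *Let $n=2$, and let $t_{ij}$ be the order of the torsion of $H_1(Y(\gamma_i,\gamma_j))$. Then $t_{02}\geq t_{01}t_{12}$. If equality holds, the $\mathrm{Spin}^c$ structures of the inputs determine that of the output.*
3. *If $n=2$ and all three pairs are standard, the product of the top classes is the top class.*

*Proof.* For $n=1$, claim (1) is the definition of the relative grading. Larger polygons can be cut into triangles, after finger moves to create the intermediate generators. So let $n=2$, write $Y_{ij}=Y(\gamma_i,\gamma_j)$, and assume by symmetry that $(\gamma_1,\gamma_2)$ is standard.

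Heegaard splittings of $\#^kS^1\times S^2$ are standard [Wal68]. The triple therefore presents a cobordism $W\colon Y_{01}\to Y_{02}$ with $d=d(\gamma_1,\gamma_2)$ two-handles. Since the triple is geodesic, $b_1$ drops by $d$. Thus the attaching circles generate a free subgroup $Z\subset H_1(Y_{01})$ of rank $d$, and $H^2(W;\mathbb Q)$ injects into $H^2(Y_{01};\mathbb Q)$.

A $\mathrm{Spin}^c$ structure on $W$ which is torsion on $Y_{01}$ is consequently torsion. Its degree shift $(c_1^2-2\chi-3\sigma)/4$ from [OS06] is $-d/2$. This proves (1).

The torsion of $H_1(Y_{01})$ injects into that of $H_1(W)=H_1(Y_{01})/Z$. The torsion of $H_1(Y_{02})$ surjects onto it, since $H_1(Y_{02})\to H_1(W)$ is onto and the ranks agree. If the orders are equal, $Z$ is a direct summand modulo torsion. Then $H^1(Y_{01})\to H^2(W,Y_{01})$ is onto, so $H^2(W)\to H^2(Y_{01})$ is injective. This proves (2).

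For (3) we use [OS03, Proposition 9.3]. If $HF^\infty$ is standard and a 2-handle is attached along a primitive class of infinite order, the induced map on $HF^\infty$ in a torsion $\mathrm{Spin}^c$ structure is onto, with standard target. So the map for $W$ is nonzero. It respects the $H_1$-actions, and the top class generates $HF^\infty(Y_{01})$ over $\Lambda^*H_1\otimes\mathbb F[U^{\pm1}]$. The image of the top class is therefore nonzero, and it has degree zero by (1). ∎

For a class with $n$ inputs, put $\operatorname{vd}(\psi)=\operatorname{ind}(\psi)+n-2$. The polygon map $\mu_n$ counts classes with $\operatorname{vd}=0$. By the lemma it has degree $n-2$, and by admissibility it is a finite sum. For a splice of $r$ classes,
$$\operatorname{vd}(\psi_1*\dots*\psi_r)=\sum_i\operatorname{vd}(\psi_i)+r-1.\tag{4.1}$$

### 4.2. Almost complex structures

We work in the cylindrical formulation, and use its transversality, compactness and gluing theorems [Lip06]. Over a polygon $P$ we use almost complex structures $j(z)\oplus j_P$. Here $j(z)$ is a complex structure on $\widehat F$, fixed near $w$, which depends on $z\in P$ and on the modulus of $P$.

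A family is *stratified* if, at the ends and over the boundary of the associahedron, it agrees with the families chosen for subtuples. Written as Beltrami coefficients, these families form a convex set. They can therefore be extended inductively over the strata, as in [Sei08, Section 9], and generic extensions are regular.

We topologize families by smooth convergence on compact subsets of $\operatorname{int}F$, uniformly over the polygons. If $F\subset F'$, a family on $F'$ restricts to $\operatorname{int}F$. Stretching the neck is one way to make this restriction converge to a given family on $F$.

### 4.3. Destabilization

Let $F\subsetneq F'$ be nested. Consider a weakly admissible geodesic tuple $\gamma'_i=\gamma_i\cup\gamma_i^0$, with $\gamma_i\subset F$ and $\gamma^0_i\subset F'\setminus F$. Suppose that the $\gamma_i^0$ are pairwise standard on $\Sigma^0$, and put $V_{ij}=\widehat{CF}(\gamma^0_i,\gamma_j^0)$. As modules,
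$$CF(\gamma_i',\gamma'_j)=CF(\gamma_i,\gamma_j)\otimes V_{ij}.$$
Mod $U$ this is an equality of complexes, because domains avoiding $w$ avoid $\partial F$.

**Proposition 4.3.** *Every generic stratified family $J$ on $F$ has a neighborhood $\mathcal U$ with the following property. If $J'$ is a generic stratified family on $F'$ whose restriction lies in $\mathcal U$, then the submodules $CF(\gamma_i,\gamma_j)\otimes\tau V_{ij}$ are preserved by all of the maps $\mu_n$, including $\mu_1=\partial$. Furthermore, the projections*
$$\pi=\mathrm{id}\otimes\varepsilon\colon CF(\gamma_i,\gamma_j)\otimes\tau V_{ij}\to CF(\gamma_i,\gamma_j)$$
*commute strictly with all of the $\mu_n$.*

For nodal almost complex structures and vanishing differentials on the $V_{ij}$, this follows from [HHSZ22, Proposition 6.5]. Step 4 below adapts the proof given there.

*Proof.* Write classes as $\psi\#\psi^0$, where $\psi^0$ has inputs $\theta_i$ and output $\theta$. The connected sum formula is
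$$\operatorname{ind}(\psi\#\psi^0)=\operatorname{ind}(\psi)+\operatorname{ind}(\psi^0)-2n_w(\psi^0).$$
Together with Lemma 4.2(1), it gives
$$\operatorname{vd}(\psi\#\psi^0)=\operatorname{vd}(\psi)+\sum_i|\theta_i|-|\theta|.\tag{4.2}$$
Within this proof we also allow, over $F'\setminus F$, the small non-split perturbations used for transversality in the connected sum gluing theorem. These are tamed by a fixed split form and keep the slices $\{p\}\times P$ holomorphic.

*Step 1: excluding classes.* Call $\psi$ *bad* if $\operatorname{vd}(\psi)<0$ and $\psi$ is not a constant bigon. We claim that for small $\mathcal U$, no class $\psi\#\psi^0$ with $\psi$ bad has a holomorphic representative. Here the almost complex structure need only be uniformly close to $J$ over a large compact subset of $\operatorname{int}F$. It need not be generic or translation invariant.

By Lemma 4.2(1), $n_w$ is bounded above on bad classes. By admissibility, only finitely many of the classes in question have nonnegative domain. If the claim fails, one of them has representatives $u_m$ for structures converging to $J$ on compact subsets of $\operatorname{int}F$.

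The class bounds the energy and the topology of $u_m$. Apply target-local Gromov compactness [Fis11] over an exhaustion of $\operatorname{int}F$, together with the usual compactness along the Lagrangians and at the ends. Mark the preimages of one point in each region, so that no part of the domain is lost. The limit has finite energy and $J$ is a product near $w$, so its singularities over $w$ are removable.

We obtain a broken $J$-holomorphic polygon on $\widehat F$ in the class $\psi$. Its polygons and nonconstant strips have $\operatorname{vd}\geq0$, by regularity of $J$. Closed components and boundary degenerations contribute a nonnegative multiple of $[\widehat F]$, which has index two. By (4.1), $\psi$ is not bad. This proves the claim, and we take $\mathcal U$ to be convex.

*Step 2: the form of the polygon maps.* By Step 1 and (4.2), there are three kinds of terms.

- Constant bigons $\psi$ contribute $\mathrm{id}\otimes\partial_V$ to $\mu_1$.
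- Classes with $\operatorname{vd}(\psi)>0$ strictly raise the total degree in the factors $V$.
- A class with $\operatorname{vd}(\psi)=0$ contributes $U^{n_w(\psi)}$ times a degree zero map
$$\Phi_\psi\colon V_{01}\otimes\dots\otimes V_{n-1,n}\to V_{0n}.$$

Suppose a class with $\operatorname{vd}=0$ is a splice of classes which are not bad. By (4.1), all but one of them are constant bigons. Counting ends of one-dimensional moduli spaces over $\psi$ thus shows that $\Phi_\psi$ is a chain map.

It follows that the submodules in the statement are preserved. Let $\lambda(\psi)\in\mathbb F$ be the scalar by which $\Phi_\psi$ acts on $H_0$. It remains to show that $\lambda(\psi)=\#\mathcal M_J(\psi)$.

*Step 3: $\lambda(\psi)$ does not depend on $J'$.* Join two choices $J',J''$ by a path whose restrictions lie in $\mathcal U$. Consider the $A_\infty$ continuation morphism. In the relation it satisfies, collect the terms whose total class on $F$ is $\psi$.

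Step 1 applies to every curve involved. So again all but one of the pieces are constant bigons on $F$, and the relation reads
$$\phi\circ\Phi'_\psi\simeq\Phi''_\psi\circ(\phi\otimes\dots\otimes\phi).$$
Here $\phi$ denotes the continuation maps of the $V_{ij}$. These are isomorphisms on $H_0=\mathbb F$.

*Step 4: computing $\lambda(\psi)$.* Take $J'$ to be the connected sum of $J$ and a generic structure on $\Sigma^0$, with a long neck. Put $k=n_w(\psi)$. The gluing theorem ([Lip06, Appendix A], [OS08, Section 5]; see [HHSZ22, Section 6] for polygons) identifies the count in $\psi\#\psi^0$ with a count of pairs $(u,u^0)$. The two curves must have the same modulus $r$, and the same divisor $\mathbf d\in\operatorname{Sym}^k(P)$ over the connected sum point. Therefore
$$\Phi_\psi=\sum_{u\in\mathcal M_J(\psi)}L_{r(u),\mathbf d(u)},$$
where $L_{r,\mathbf d}$ counts curves on $\Sigma^0$ with prescribed modulus and divisor. We show that $L_{r,\mathbf d}$ acts by $1$ on $H_0$.

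Move $(r,\mathbf d)$ along a generic path. The only degenerations are index one strips missing the connected sum point, so $L_{r,\mathbf d}$ changes by a chain homotopy. Now move $r$ to a vertex of the associahedron, and move $\mathbf d$ into the $i$th input end. In the limit, $L_{r,\mathbf d}$ becomes the corresponding strip count on $V_{i-1,i}$, followed by an iterated triangle product on $\widehat{CF}$.

By Lemma 4.2(3), the triangle product acts by $1$ on $H_0$. So $L_{r,\mathbf d}$ acts by the scalar $\lambda_k(\gamma^0_{i-1},\gamma^0_i)$ of the strip count, for any choice of $i$.

Apply this conclusion to a triple $(\tilde\gamma,\gamma^0_{i-1},\gamma^0_i)$, where $\tilde\gamma$ is a small Hamiltonian translate of $\gamma^0_{i-1}$. It gives $\lambda_k(\gamma^0_{i-1},\gamma_i^0)=\lambda_k(\tilde\gamma,\gamma^0_{i-1})$. For a pair of small translates, the number of index $2k$ strips from the top generator to itself with a prescribed generic divisor is odd [Zem21, Equation (31)]. This is the count used in the proof of [HHSZ22, Proposition 6.5]. Hence $\lambda_k=1$. ∎

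## 5. The Floer complex of a family

In this section, we associate a coherent diagram to a family of splittings over a simplicial complex $K$. We order the simplices of $K$ by reverse inclusion. A chain $\sigma_0\supsetneq\dots\supsetneq\sigma_l$ is called a *flag*.

**Definition 5.1.** A *Heegaard family* over $K$ consists of the following.

1. A surface $F_v$ for each vertex $v$, such that the surfaces of each simplex $\sigma$ are pairwise nested. Write $F_\sigma^-$ for the smallest and $F_\sigma^+$ for the largest.
2. Handlebodies $A_\sigma,B_\sigma$ on $F_\sigma^+$, each having attaching curves which avoid $\partial F_v$ for all $v\in\sigma$.

For every flag, we require that the restriction to $F^+_{\sigma_l}$ of
$$(A_{\sigma_l},\dots,A_{\sigma_0},B_{\sigma_0},\dots,B_{\sigma_l})\tag{5.1}$$
be geodesic. On this surface, any two of the $A$'s and any two of the $B$'s must be standard. On $F^+_{\sigma_l}\setminus F^-_{\sigma_l}$, any two entries must be standard.

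A *word* is a subsequence of (5.1) of length at least two. Its *carrier* is the smallest simplex occurring in it. The carrier of a subword contains the carrier of the word.

*Floer data* for a family consist of four choices: attaching curves, almost complex structures, top-degree chains, and a compression rule. We describe them in turn. In each case we show that choices on the boundary of a simplex $\sigma$ extend over $\sigma$. This step involves finitely many new words.

### 5.1. Curves and almost complex structures

Choose attaching curves $\mathbf a_\sigma,\mathbf b_\sigma$ as in Definition 5.1(2). We require each word to be in general position and weakly admissible on the largest surface of its carrier. This is achieved by winding $\mathbf a_\sigma$, and then $\mathbf b_\sigma$, along dual curves, as in [OS04, Section 5]. The dual curves can be taken to avoid every $\partial F_v$ with $v\in\sigma$.

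Next, we need the almost complex structures on each surface to be very close to those on the smaller surfaces. We use an ultrafilter to keep track of the order of the quantifiers. Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. A statement holds for *almost all* $(n_p,\dots,n_q)$ if it holds for $\omega$-almost every $n_p$, for $\omega$-almost every $n_{p+1}$, and so on, in that order.

For each word $t$ and each surface $F$ of its carrier, choose generic stratified families
$$J^F_t(n_1,\dots,n_{g-1}),\qquad g=g(F),\quad n_i\in\mathbb N,$$
compatible with those of the subwords. If $F\subsetneq F'$ are surfaces of the carrier, of genera $g<g'$, we impose the following condition.

> $(*)$ For all $n_1,\dots,n_{g-1}$ and every neighborhood $\mathcal U$ of $J^F_t$, the restriction of $J^{F'}_t$ lies in $\mathcal U$ for almost all $(n_g,\dots,n_{g'-1})$.

Condition $(*)$ is transitive, and the surfaces of a carrier are linearly ordered. So it suffices to arrange it for consecutive surfaces.

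Induct on the length of a new word, and then on the surface. Fix a metric for the topology of Section 4.2. Among generic extensions of the prescribed boundary values, choose $J^{F'}_t$ so that the distance of its restriction from $J^F_t$ is within $1/n_g$ of the infimum. By induction, the boundary values converge to those of $J_t^F$ in the sense of $(*)$. Interpolating with cutoff functions, over larger and larger compact subsets of $\operatorname{int}F$, shows that the infimum tends to zero. Thus $(*)$ holds.

For a given word and surface, there are finitely many possible polygon maps of the correct degree. Exactly one occurs for almost all values of the parameters, and from now on $\mu_n$ means that map. Any finite collection of these maps is computed by a single choice of parameters. They therefore satisfy the $A_\infty$ relations. By $(*)$, they also satisfy Proposition 4.3 for every pair of surfaces of the carrier.

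### 5.2. Truncated complexes

Let $F_0\subsetneq\dots\subsetneq F_k$ be the surfaces of $\sigma$. Let $(\gamma,\gamma')$ be a word whose carrier contains $\sigma$, and let $V_j$ be its hat complex on $F_j\setminus F_{j-1}$. Define
$$N_\sigma(\gamma,\gamma')=CF(F_0;\gamma,\gamma')\otimes\tau\big(V_1\otimes\tau(V_2\otimes\cdots\otimes\tau V_k)\big)\subseteq CF(F_k;\gamma,\gamma').$$
By (2.2), this is the intersection of the submodules of Proposition 4.3 for the pairs $F_j\subset F_k$. Hence the $N_\sigma$ are closed under all polygon maps.

The projection
$$\pi\colon N_\sigma(\gamma,\gamma')\to CF(F_0;\gamma,\gamma')\tag{5.2}$$
is a quasi-isomorphism mod $U$, by Section 2.3. Both sides are finitely generated, free and graded, so it is a homotopy equivalence.

Suppose $\sigma'\subseteq\sigma$, and let $F^+_{\sigma'}=F_j$. The projection to $F_j$ is a chain map. Reducing mod $U$ shows that the differentials on $V_1,\dots,V_j$ are the same whether computed on $F_j$ or on $F_k$. Since $\mathrm{id}\otimes\varepsilon$ preserves truncations, the projection gives a map
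$$\rho\colon N_\sigma\to N_{\sigma'}.$$
When $j=k$, this is just the inclusion. The maps $\rho$ commute strictly with all $\mu_n$. They compose strictly, by uniqueness of $\varepsilon$. We apply them without comment when forming products below.

### 5.3. Top-degree chains

For each flag with $l\geq1$, choose
$$\Theta^B_{\sigma_0\cdots\sigma_l}\in N_{\sigma_l}(\mathbf b_{\sigma_0},\mathbf b_{\sigma_l})$$
of degree $l-1$. For $l=1$ it should be a cycle representing the top class. In general we require
$$\sum_{0=i_0<\dots<i_r=l}\mu_r\big(\Theta^B_{\sigma_{i_0}\cdots\sigma_{i_1}},\dots,\Theta^B_{\sigma_{i_{r-1}}\cdots\sigma_{i_r}}\big)=\sum_{0<i<l}\Theta^B_{\sigma_0\cdots\widehat{\sigma_i}\cdots\sigma_l}.\tag{5.3}$$

These chains are constructed by induction on $l$. The term with $r=1$ is $\partial\Theta^B_{\sigma_0\cdots\sigma_l}$. By the $A_\infty$ relations, the other terms add up to a cycle of degree $l-2$. By (5.2), we may test whether it is a boundary on $F^-_{\sigma_l}$, where the pair is standard. For $l=2$ its class vanishes by Lemma 4.2(3). For $l>2$ the homology group vanishes.

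Choose $\Theta^A_{\sigma_0\cdots\sigma_l}\in N_{\sigma_l}(\mathbf a_{\sigma_l},\mathbf a_{\sigma_0})$ in the same way, with the order of the inputs reversed. Finally, choose a compression rule $c$ on the poset of simplices.

### 5.4. The coherent diagram

**Proposition 5.2.** *Floer data given over a subcomplex of $K$ extend over $K$. They determine a coherent diagram with $C_\sigma=N_\sigma(\mathbf a_\sigma,\mathbf b_\sigma)$. Its restriction to a subcomplex depends only on the data over that subcomplex.*

*Proof.* Extension was proved above, one simplex at a time.

Fix a flag. We let $\mathcal O_l$ act on the complexes $N_{\sigma_l}(\mathbf a_{\sigma_i},\mathbf b_{\sigma_j})$ by
$$[\mathbf i|\mathbf j]\cdot\mathbf x=\sum\mu_{r+s+1}\big(\Theta^A_{\mathbf i_r},\dots,\Theta^A_{\mathbf i_1},\mathbf x,\Theta^B_{\mathbf j_1},\dots,\Theta^B_{\mathbf j_s}\big).$$
The sum is over all ways of cutting $\mathbf i$ and $\mathbf j$ into consecutive subchains which share endpoints. A singleton contributes no inputs.

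This respects differentials, as one sees by summing the $A_\infty$ relations. Terms whose inner operation omits $\mathbf x$ give, by (5.3), the deletion terms in the differential of $[\mathbf i|\mathbf j]$. The other terms give the compositions and the commutator with $\partial$.

Now define
$$f_{\sigma_0\cdots\sigma_l}(\mathbf x)=c_{\sigma_0\cdots\sigma_l}\cdot\rho(\mathbf x).$$
The maps $\rho$ intertwine the actions. So (2.1) for $c$ implies (2.1) for $f$. ∎

## 6. Doubling in families

In this section, we construct a Heegaard family which joins each splitting to its conjugate through its double.

### 6.1. The construction

For $x\in\mathcal P$, write $F_x=F_{S_x}$ and $g_x=|S_x|$. Let $\alpha$ be the handlebody given by the belt circles, and let $\beta_x$ be the one given by $B_x$. Let $\overline F_x$ be the mirror image of $F_x$, and put
$$DF_x=F_x\cup_e\overline F_x.$$
Capping off $DF_x$ gives $\partial(F_x\times[0,1])$. Write $\Delta_x$ for the handlebody $F_x\times[0,1]$. Its attaching curves are the doubles of arcs, with ends on $e$, which cut $F_x$ into a disk.

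We extend each of these handlebodies to larger surfaces by adding the belt circles $m_i$ or $\overline m_i$ of the new handles. Adding a common belt circle to a pair changes neither its distance nor whether it is standard.

Let $\Lambda=\{+,-,0\}$, ordered by $+<0$ and $-<0$. Let $K$ be the nerve of $\mathcal P\times\Lambda$, so that $|K|=|\mathcal P|\times[-1,1]$. To the vertices $(x,+)$, $(x,-)$ and $(x,0)$ assign $F_x$, $\overline F_x$ and $DF_x$, respectively.

Let $\sigma$ be a simplex. Among its vertices of sign $\pm$, let $x$ and $y$ be the least and greatest elements of $\mathcal P$ which occur. Among its vertices of sign $0$, let $z$ be the least. Put $b=b_1(Y)$. We define the handlebodies by the following table, whose last two columns are used in the next proof.

| Signs in $\sigma$ | $A_\sigma$ | $B_\sigma$ | $h(A_\sigma)$ | $h(B_\sigma)$ |
|---|---|---|---|---|
| $+$ | $\alpha$ | $\beta_x$ | | |
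| $-$ | $\overline\beta_x$ | $\overline\alpha$ | | |
| $+,0$ | $\alpha\cup\overline\beta_z$ | $\beta_x\cup\overline\beta_y$ | $b-g_z$ | $g_x-g_y$ |
| $-,0$ | $\alpha\cup\overline\beta_x$ | $\alpha\cup\overline\alpha$ | $b-g_x$ | $0$ |
| $0$ | $\alpha\cup\overline\beta_z$ | $\Delta_z$ | $b-g_z$ | $g_z$ |

**Lemma 6.1.** *This is a Heegaard family.*

*Proof.* Conditions (1) and (2) of Definition 5.1 hold by construction. For the conditions on flags, we record three computations.

First, $d(\alpha,\beta_x)=g_x-b$. For $x\leq y$, Definition 3.1 shows that $(F_y;\beta_x,\beta_y)$ presents the double of $B_x$. This pair is therefore standard, with distance $g_y-g_x$.

Second, $(DF_z;H\cup\overline{H'},\Delta_z)$ is the double of the splitting $(F_z;H,H')$, and presents the same manifold [HHSZ22, Section 3.2]. Hence
$$d(H\cup\overline{H'},\Delta_z)=g_z+d(H,H').$$

Third, let $z\leq z'$. Cut $(\Delta_z,\Delta_{z'})$ along the doubles of the arcs $D\cap\mathbb T_i$, for $i\in S_{z'}\setminus S_z$. One summand is $(\Delta_z,\Delta_z)$. Each of the others is the double of the genus one splitting of $S^1\times S^2$. So the pair is standard, with distance $g_{z'}-g_z$.

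Now fix a flag. As the simplex shrinks, $x$ and $z$ increase and $y$ decreases, while $x\leq y\leq z$ wherever these are defined.

If $\sigma_l$ has only the sign $+$, the restricted tuple is $(\alpha,\dots,\alpha,\beta_{x_0},\dots,\beta_{x_l})$. It is geodesic by the first computation, and it consists of belt circles outside $F_{x_l}$. The sign $-$ is symmetric.

Otherwise all simplices of the flag contain the sign $0$. The three computations show that any two $A$'s, and any two $B$'s, are standard. They also show that the distance for these pairs, and for each pair $(A_{\sigma_i},B_{\sigma_i})$, is the increase in $h$ from left to right in (5.1). The distances telescope, so the tuple is geodesic.

Finally, consider the entries outside $F^-_{\sigma_l}$. They consist of belt circles, unless $\sigma_l$ has signs $+,0$. In that case they also contain handlebodies $\overline\beta_u$, with all of the indices $u$ lying in one chain of $\mathcal P$. These are pairwise standard by the first computation. ∎

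The same formulas define a Heegaard family over the nerve of $\mathcal P\times\Lambda\times\{0<\dots<n\}$, by ignoring the last coordinate.

### 6.2. The transition maps

Choose Floer data. The complexes at $(x,+)$, $(x,-)$ and $(x,0)$ are the Floer complexes of a diagram for the splitting $x$, of one for its conjugate, and of one for its double.

Let $u$ be the least vertex of $\sigma$. On $F_u$, the handlebodies of $\sigma$ agree with those of $u$. By Lemma 2.1, $f_{\sigma u}$ is homotopic to (5.2) followed by the usual triangle maps for an alpha and a beta equivalence. It is therefore a homotopy equivalence.

For an edge $\sigma=\{u<v\}$, define the homotopy class
$$\Psi_{uv}=f_{\sigma v}\circ f_{\sigma u}^{-1}.$$
By (2.1), these classes are compatible with composition. Moreover, every $f_{\sigma\sigma'}$ is identified with the class $\Psi$ between the least vertices of $\sigma$ and $\sigma'$.

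Realize a chain in $\mathcal P$ by tangles, so that its diagrams are embedded in $Y$.

**Proposition 6.2.** *Each $\Psi_{uv}$ is the transition map of [JTZ21] between the corresponding embedded diagrams. In particular, the coherent diagram is a local system.*

*Proof.* Any two sets of Floer data over an edge extend over its product with an interval. The maps in the interval direction are the usual transition maps on a fixed surface. We may therefore compute with convenient data.

In the cases below, $A_\sigma$ and $B_\sigma$ agree outside $F_u$. Take their curves there to be small translates, and use a long neck. The inverse of (5.2) is then the 1-handle map $\mathbf x\mapsto\mathbf x\times\theta^+$.

*Edges $(x,+)<(y,+)$.* The map is the 1-handle map followed by the triangle map from $\beta_x$ to $\beta_y$. Put $k=g_y-g_x$. Let $C$ be the compression body formed by a collar of $\partial B_x$ and the $k$ new handles.

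Then $B_x=C\cup B_y$ is a Heegaard splitting of a handlebody. Every such splitting is a stabilization of the trivial one [ST93]. Hence $C$ has a complete disk system with boundaries $m_1',\dots,m'_k$, and $B_y$ has attaching curves $\beta'\cup\{\ell_1,\dots,\ell_k\}$, such that
$$|m_i'\cap\ell_j|=\delta_{ij},\qquad m_i'\cap\beta'=\emptyset.$$
The curves $\beta'\cup\{m'_i\}$ represent the extension of $\beta_x$ to $F_y$.

The triangle map is thus the map for 2-handles attached along the $\ell_j$. The doubles of the disks bounded by the $m_i'$ are the belt spheres of another handle decomposition of the same 1-handle cobordism. The 2-handles cancel those 1-handles.

All of this takes place away from $H_{S_x}$. So the composite cobordism is a product, and it identifies its ends by a diffeomorphism which is the identity on $H_{S_x}$. Such a diffeomorphism is unique up to isotopy rel $H_{S_x}$.

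Up to homotopy, cobordism maps depend only on the cobordism and its basepoint path, and a product induces the transition map [OS06, Zem15]. This proves the claim. The edges $(x,-)<(y,-)$ are symmetric.

*Edges $(x,\pm)<(x,0)$.* For the sign $+$, the map is
$$CF(\alpha,\beta)\to CF(\alpha\cup\overline\beta,\beta\cup\overline\beta)\to CF(\alpha\cup\overline\beta,\Delta),$$
the 1-handle map followed by the triangle map with the top class. Zemke proved that this is the transition map from a diagram to its double ([Zem21, Section 7]; see [HHSZ22, Proposition 3.4]). For the sign $-$, apply the same result to the conjugate diagram, which has the same double.

All other edges follow from these by composition and inversion. ∎

## 7. Completing the proof of naturality

*Proof of Theorem 1.1.* Let $K_\pm\subset K$ be the nerves of $\mathcal P\times\{\pm\}$. Choose Floer data over $K_+$. By Propositions 5.2 and 6.2 they give a local system $\mathcal{CF}(Y)$ over $|\mathcal P|$. By Theorem 1.3 this space is $BG$.

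Reflect the surfaces and the polygons, and exchange the roles of $A$ and $B$, also in the compression rule. This gives Floer data over $K_-$. Reflection is a bijection on holomorphic polygons. So the tautological maps $\eta$ form a strict isomorphism from the resulting diagram $\overline{\mathcal{CF}}(Y)$ to $\mathcal{CF}(Y)$.

By Proposition 5.2, the data over $K_+\sqcup K_-$ extend over $K$. We obtain a local system over $BG\times[-1,1]$. Transport along the interval is an equivalence of local systems
$$\Psi\colon\mathcal{CF}(Y)\to\overline{\mathcal{CF}}(Y),$$
and we define $\iota=\eta\circ\Psi$.

At a vertex, Proposition 6.2 identifies $\Psi$ with the transition map from $\mathcal H$ to $\overline{\mathcal H}$ through the double. This proves (1).

A loop of edges in $|\mathcal P|$ lifts to a path of edges in $|\mathcal X|$ from a tangle $T$ to $\phi(T)$, where $\phi$ is the corresponding mapping class. By Proposition 6.2, the monodromy is the transition map between these embedded diagrams, composed with the tautological map of $\phi$. This is the action of [JTZ21], which proves (2).

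For (3), use the family over the nerve of $\mathcal P\times\Lambda\times\{0<\dots<n\}$. Suppose that data are given over $\partial\Delta^n$, with the two ends related by reflection. Extend them over the $+$ end, reflect to the $-$ end, and then extend over the remaining simplices. Both extensions exist by Proposition 5.2.

The ultrafilter is also immaterial. Data defined using $\omega$ and $\omega'$ pull back, along the two projections, to data indexed by $\mathbb N\times\mathbb N\cong\mathbb N$ with the product ultrafilter. This changes none of the maps, and the preceding paragraph then applies. ∎

*Proof of Theorem 1.2.* We first check that the diagram respects $\mathrm{Spin}^c$ structures. Consider a term of $f_{\sigma_0\cdots\sigma_l}$. Splice its polygons, and cut the resulting class so as to combine the $A$'s with one another and the $B$'s with one another. This leaves two triangles on
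$$(A_{\sigma_l},A_{\sigma_0},B_{\sigma_0},B_{\sigma_l}).$$

The inner and outer pairs both present connected sums of $Y$ with copies of $S^1\times S^2$. Equality therefore holds in Lemma 4.2(2) for both triangles. Thus $f_{\sigma_0\cdots\sigma_l}$ sends each $\mathrm{Spin}^c$ summand into the same summand as $f_{\sigma_0\sigma_l}$ does.

After pulling back to the covering space $BG_{\mathfrak s}$, the summands for $\mathfrak s$ consequently form a local system. Since $\mathfrak s$ is self-conjugate, $\iota$ restricts to it. The cone construction of Section 2.1 gives a coherent diagram over $\mathbb F[U,Q]/Q^2$. Its edge maps are equivalences mod $Q$, and hence are equivalences. Its fiber is $CFI^-(Y,\mathfrak s)$ by Theorem 1.1(1), and independence of choices follows from Theorem 1.1(3). ∎
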